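\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathpazo}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{ques}[theorem]{Open Question}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\ed}{\Delta_{\textnormal{\textsf{edit}}}}
\newcommand{\ham}{\Delta_{\textnormal{\textsf{Hamming}}}}
\newcommand{\lcs}{\textnormal{\textsf{LCS}}}
\newcommand{\slcs}{\widetilde{\textnormal{\textsf{LCS}}}}
\newcommand{\df}{\textnormal{\textsf{def}}}
\newcommand{\wt}{\textnormal{\textsf{wt}}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\title{Near-Isometric Embeddings of\\ Every Finite Metric into Edit Metric}
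\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A map $\varphi$ from a finite metric space $(X,d)$ to $\{0,1\}^L$ has \emph{distortion} $D$ if, after a common rescaling, the edit distance between $\varphi(x)$ and $\varphi(y)$ always lies between $d(x,y)$ and $D\cdot d(x,y)$. Bhattacharya et al.\ [ICALP'26] embedded the Hamming cube with distortion $1$ at a constant rate. For an arbitrary $N$-point space, the best distortion previously available, at any length, appears to be the $O(\log N)$ that follows from Bourgain's theorem.\vspace{0.1cm}

We prove that the edit metric is universal. \emph{Every} $N$-point metric space with aspect ratio $\Phi$ embeds with distortion $1+\eps$ into binary strings of length $\Phi\cdot 2^{\mathrm{poly}(\log N/\eps)}$, whereas length $\Omega(N+\Phi)$ is necessary. The proof writes the metric as the distance between cosets of a linear code with a narrow trellis, and then realizes this coset distance by strings.\vspace{0.1cm}

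Consequently, in quasi-polynomial time, problems such as the traveling salesman problem are as hard to approximate on binary strings as on general metrics. We also determine the Banach spaces that contain a bi-Lipschitz copy of the edit metric: they are exactly the spaces with no finite cotype.\vspace{0.1cm}

Finally, we show that distortion exactly $1$ is possible for every rational metric whose triangle inequalities are strict, and that the $\ell_1$-powers of any fixed finite metric space embed near-isometrically at a constant rate.
\end{abstract}

\section{Introduction}

The edit distance $\ed(u,v)$ is the least number of insertions, deletions and substitutions that turn the string $u$ into the string $v$. Much of what we know about its geometry comes from comparing it with other metrics. Embeddings \emph{out of} the edit metric yield algorithms, and the distortion needed to embed it into $\ell_1$ is now known up to the constant in the exponent~\cite{OR07,Ope26}. Embeddings \emph{into} the edit metric yield lower bounds, since a problem that is hard in the embedded space is also hard on strings. This paper is about the second direction.

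Let $(X,d)$ be a metric space with $N\ge2$ points. Its \emph{aspect ratio} is the ratio between its largest and its smallest nonzero distance. A map $\varphi:X\to\{0,1\}^L$ is an embedding with \emph{length} $L$, \emph{distortion} $D$ and \emph{scale} $\lambda>0$ if
\[
\lambda\cdot d(x,y)\ \le\ \ed(\varphi(x),\varphi(y))\ \le\ D\lambda\cdot d(x,y)\qquad\text{for all }x,y\in X.
\]
Following~\cite{BDG26}, we call an embedding with distortion $1$ a \emph{$1$-embedding}.

\subsection{Quest for a Universal Embedding}

Bhattacharya, Dey, Goldenberg, Habib, Haeupler, Karthik and Kouck\'y~\cite{BDG26} embedded the Hamming cube $\{0,1\}^n$ isometrically into binary strings of length $8n$, and used this to transfer a range of hardness results to the edit metric. This route only reaches subsets of $\ell_1$. Combined with Bourgain's theorem~\cite{Bou85}, it embeds every $N$-point space with distortion $O(\log N)$, and expanders show that no embedding through $\ell_1$ does better~\cite{LLR95}. The edit metric is known to contain some spaces that are far from $\ell_1$, but those spaces were designed around the way strings behave under shifts. So the basic question remains:

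\begin{center}
\textit{Which finite metric spaces embed into the edit metric with small distortion,\\ and how long must the strings be?}
\end{center}

Our main result is that all of them do, and that quasi-polynomial length is enough.

\begin{theorem}[Universality]\label{thm:main}
Let $\eps\in(0,\frac12]$. Every $N$-point metric space with aspect ratio $\Phi$ embeds into the binary edit metric with distortion $1+\eps$ and length at most
\[
\Phi\cdot 2^{O\left(\eps^{-4}\log^4(N/\eps)\right)}.
\]
A zero-error randomized algorithm finds the embedding in expected time polynomial in this bound and in the size of the input.
\end{theorem}

To our knowledge, even the qualitative statement, with no bound on the length, is new. We give two consequences.

\paragraph{Approximation Algorithms.}
In a \emph{metric minimization problem}, an instance is a finite metric space together with side information, such as a set of terminals or a number of centers. The feasible solutions do not depend on the distances. The cost of each solution is a nondecreasing function of the distances, homogeneous of some fixed degree $r>0$. Examples are the traveling salesman problem (TSP) and the discrete Steiner tree, $k$-median, $k$-means and $k$-center problems. The reductions in~\cite{BDG26} show that such a problem is as hard on strings as in the Hamming metric. We can now replace the Hamming metric by an arbitrary one.

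\begin{corollary}\label{cor:opt}
Suppose that a metric minimization problem has a quasi-polynomial time $\alpha$-approximation algorithm on sets of binary strings under edit distance. Then, for every fixed $\eps>0$, it has a $(1+\eps)\alpha$-approximation algorithm, running in expected quasi-polynomial time, on all $N$-point metric spaces of aspect ratio $2^{\mathrm{polylog}\,N}$.
\end{corollary}

Indeed, Theorem~\ref{thm:main} with distortion $(1+\eps)^{1/r}$ preserves the cost of every solution within a factor $1+\eps$, up to a common scale. For TSP the condition on the aspect ratio can be dropped: adding $\eps\diam(X)/N$ to all nonzero distances changes the cost of a tour by a factor of at most $1+\eps$. Since edit distances can be computed in polynomial time, TSP on binary strings and general metric TSP have the same approximation threshold in randomized quasi-polynomial time, whatever that threshold is.

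\paragraph{Normed Spaces.}
A Banach space has \emph{no finite cotype} if it contains the spaces $\ell_\infty^n$, $n\geq 1$, with uniformly bounded distortion.

\begin{corollary}\label{cor:banach}
The space $(\{0,1\}^*,\ed)$ admits a bi-Lipschitz embedding into a Banach space $Y$ if and only if $Y$ has no finite cotype.
\end{corollary}

If such an embedding exists, then by Theorem~\ref{thm:main} all finite metric spaces embed into $Y$ with uniformly bounded distortion, and this is known to rule out finite cotype~\cite{MN08}. Conversely, balls in the edit metric are finite, and every metric space with finite balls has a bi-Lipschitz embedding into every Banach space with no finite cotype~\cite{BL08}.

\subsection{Exact Embeddings and Constant Rate}

The embedding of the Hamming cube in~\cite{BDG26} is exact and has constant rate. Both features extend far beyond that example. Call a metric \emph{strict} if $d(x,z)<d(x,y)+d(y,z)$ for all distinct $x,y,z$. Every finite metric is a limit of strict rational metrics.

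\begin{theorem}\label{thm:exact}
Every strict $N$-point metric with integer distances at most $\Phi$ has a $1$-embedding into the binary edit metric of length $(N\Phi)^{O(\Phi\log N)}$.
\end{theorem}

For a metric space $(M,d)$, let $M^n$ carry the metric $\sum_{i=1}^n d(x_i,y_i)$. When $M$ has two points, this is the Hamming cube.

\begin{theorem}\label{thm:rate}
For every finite metric space $M$ and every $\eps>0$ there is a constant $K$ such that, for all $n$, the space $M^n$ embeds into the binary edit metric with distortion $1+\eps$ and length at most $Kn$. If $M$ is strict and has rational distances, the same holds with distortion $1$.
\end{theorem}

This gives embeddings of optimal length for the local geometry of sparse graphs.

\begin{corollary}\label{cor:graphs}
Fix integers $\delta,r\ge1$ and $\eps>0$. If $G$ is an $N$-vertex graph of maximum degree $\delta$ with shortest-path distance $d_G$, then the metric $\min\{d_G,r\}$ embeds into the binary edit metric with distortion $1+\eps$ and length $O(\log N)$.
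\end{corollary}

\subsection{Limits on the Length}

In Theorem~\ref{thm:main}, the dependence on $\Phi$ is optimal, and the dependence on $N$ cannot be made sublinear.

\begin{theorem}\label{thm:lower}
Let $D<3$. Every embedding with distortion $D$ of a space with aspect ratio $\Phi$ has length at least $\Phi/D$. Moreover, for every even $N$, some $N$-point space with distances in $\{1,2,3\}$ requires length at least $(N-5)/4$ for distortion $D$.
\end{theorem}

We do not know whether polynomial length always suffices, or whether strictness is needed in Theorem~\ref{thm:exact}. See Section~\ref{sec:lower}.

\subsection{Related works}

\paragraph{Embeddings into Edit Metric.}
The history of Hamming-to-edit embeddings is surveyed in~\cite{BDG26}. Embeddings between different string metrics and different alphabets are studied in~\cite{BDGK24}. Andoni et al.~\cite{ADG03} found the complete bipartite graphs $K_{2,n}$ inside the edit metric, and deduced that it does not embed isometrically into $\ell_1$.

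\paragraph{Shifts and Quotients.}
Shifting a string is cheap in edit distance. This fact drives the $\ell_1$ lower bounds of Khot and Naor~\cite{KN06} and of Krauthgamer and Rabani~\cite{KR09}, and it is applied recursively by Andoni, Krauthgamer and Onak~\cite{AKO10}. Khot and Naor also study quotients of the cube by linear codes, and recall Banach's theorem that every separable Banach space is a quotient of $\ell_1$. Our proof can be read as an efficient discrete version of that theorem.

The closest work in technique is the recent $\exp(\Omega(\sqrt{\log L\log\log L}))$ lower bound on the $\ell_1$ distortion of length-$L$ strings~\cite{Ope26}. We take two devices from it. The first is to list the translates of a state as rows separated by fresh markers. The second is a binary delimiter code. There, each device loses a constant factor, and they are applied to one specially built family of strings. Lemmas~\ref{lem:rows} and~\ref{lem:binary} are versions with no loss. The use of these devices to realize coset metrics of narrow codes, and the representation of arbitrary metrics by such codes, are the new ingredients here.

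\paragraph{Other Tools.}
The width of a code, defined below, is a bound on its trellis state complexity, a classical notion in coding theory~\cite{Var98}. We use the random hierarchical partitions of Fakcharoenphol, Rao and Talwar~\cite{FRT04}, which build on the work of Bartal~\cite{Bar96}. Section~\ref{sec:concat} follows the idea of~\cite{BDG26} that synchronization strings~\cite{HS21,CHL19} force an alignment to stay on the diagonal.

\subsection{Organization of Paper}

Section~\ref{sec:overview} gives an overview and Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:codes} defines narrow codes. Section~\ref{sec:strings} embeds their coset metrics into the edit metric, and Section~\ref{sec:flows} represents metric spaces by them. Section~\ref{sec:concat} shows how to add edit distances. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Theorems~\ref{thm:exact} and~\ref{thm:rate} and Corollary~\ref{cor:graphs} are proved in Section~\ref{sec:exact}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.

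\section{Proof Overview}\label{sec:overview}

\subsection{Making One Direction Free}

Suppose that strings $U(a)$, indexed by vectors $a\in\F_p^m$, realize a translation-invariant distance $d$. Fix a vector $g$ and a large integer $R$, and form the string
\[
U(a)\ \#\cdots\#\ U(a+g)\ \#\cdots\#\ U(a+2g)\ \#\cdots\#\ \cdots\ U(a+(R-1)g)\ \#\cdots\#,
\]
where $\#$ is a new symbol. Replacing $a$ by $a+\sigma g$ only moves the rows by $\sigma$ places, at a cost that does not grow with $R$. On the other hand, no alignment does better than to compare the rows one by one at the best offset. So, up to a negligible error, the new strings realize $R\cdot\min_\sigma d(a+\sigma g,b)$. We have taken a quotient by the direction $g$, at the price of a factor of about $R$ in the length.

Starting from a weighted Hamming metric and repeating this step, we can take the quotient by any linear code. This already proves universality. Indeed, $d(x,y)$ is the least cost of a unit flow from $x$ to $y$ in the complete graph on $X$, and these flows form a coset of the cycle space. However, the cycle space has dimension about $N^2/2$, so the strings have exponential length.

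\subsection{Saving Length with Narrow Codes}

Generators with disjoint supports can be handled side by side, so that their lengths add instead of multiplying. Say that a code has \emph{width} $k$ if, in a linear order of the coordinates, at most $k$ parity checks cross any cut. Halving the coordinates recursively, we find that each dyadic interval needs only $k$ generators beyond those of its two halves. Each coordinate therefore goes through $O(k\log m)$ quotient steps, and polylogarithmic width gives quasi-polynomial length.

\subsection{Representing a Metric by a Narrow Code}

The cycle space of a complete graph, or of an expander, is not narrow. We replace it by a larger code that is narrow and has the same relevant distances. Give each vertex $u$ its own copy $f(u,v)$ of the flow on each incident edge. Conservation of flow at $u$ is then a local check. What makes the code wide is the family of constraints $f(u,v)+f(v,u)=0$. We keep only $2s$ Reed--Solomon checks of these constraints. A vector that passes the checks is either a genuine flow or violates more than $2s$ constraints. If $s$ is at least the aspect ratio, the second option costs more than any path.

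A general metric may have a huge aspect ratio. We therefore take a hierarchical partition and use a separate set of checks for each cluster, involving only the edges whose smallest enclosing cluster it is. Cheating in a cluster lets the flow jump for free inside that cluster, but nowhere else. This does not pay if each of those edges has length at least $1/s$ times the diameter of the cluster. We enforce this condition by adding a small multiple of a random tree metric to $d$. With $s=O(\eps^{-1}\log N)$, distances change by a factor of only $1+\eps$ on average.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and $[n]=\{1,\dots,n\}$. We write $[\mathcal P]$ for the indicator of a statement $\mathcal P$. A product of strings is their concatenation in increasing order of the index.

\paragraph{Alignments.}
An \emph{alignment} of $u$ and $v$ is a set of pairs of positions, strictly increasing in both coordinates. Its cost is the number of unaligned positions plus the number of aligned pairs with different symbols, and $\ed(u,v)$ is the least cost. A pair $(i,i)$ is \emph{vertical}. We write $\lcs(u,v)$ for the largest size of an alignment that only pairs equal symbols, and $\slcs(u,v)$ for the same maximum over alignments with no vertical pair. For strings of equal length, the \emph{deficit} is $\df(u,v)=|u|-\lcs(u,v)$. We use three standard facts.
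\begin{enumerate}
\item[(E1)] $\ed(uu',vv')\le\ed(u,v)+\ed(u',v')$.
\item[(E2)] $\ed(PuP',PvP')=\ed(u,v)$.
\item[(E3)] If $u=u_1\cdots u_n$, then any string $v$ can be cut into possibly empty pieces $v=v_1\cdots v_n$ with $\ed(u,v)=\sum_i\ed(u_i,v_i)$.
\end{enumerate}

\paragraph{Hierarchies.}
A \emph{hierarchy of depth $H$} on $X$ is a family of subsets of size at least two, called \emph{clusters}, with the following properties: $X$ is a cluster, any two clusters are nested or disjoint, and every point lies in at most $H$ clusters. For $x\neq y$, let $Q(x,y)$ be the smallest cluster containing both points.

\begin{theorem}[\cite{FRT04}]\label{thm:frt}
There are a constant $c_0$ and a randomized polynomial-time algorithm that, given an $N$-point metric space of aspect ratio at most $\Phi$, outputs a hierarchy of depth $O(\log 2\Phi)$ with $\mathbb E[\diam Q(x,y)]\le c_0\log N\cdot d(x,y)$ for all $x\ne y$.
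\end{theorem}

The result is usually stated for a random dominating tree metric with one level per power of two. The clusters are the leaf sets of its subtrees, and $\diam Q(x,y)$ is at most the tree distance between $x$ and $y$.

\paragraph{The Local Lemma.}
Consider finitely many events determined by independent random variables, and write $A\sim B$ if the distinct events $A$ and $B$ share a variable. Suppose that numbers $z_A\in(0,1)$ satisfy $\Pr[A]\le z_A\prod_{B\sim A}(1-z_B)$ for every $A$. Then some assignment avoids all the events. Repeatedly resampling the variables of an event that holds finds one after at most $\sum_A z_A/(1-z_A)$ steps in expectation~\cite{MT10}.

\section{Narrow Codes}\label{sec:codes}

Let $p$ be a prime and let $w_1,\dots,w_m$ be positive integer weights. For $I\subseteq[m]$ put $w(I)=\sum_{e\in I}w_e$. The weight of $f\in\F_p^m$ is $\wt(f)=\sum_{e:f_e\ne0}w_e$.

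\begin{defi}[Coset Metric]
For a linear code $C\subseteq\F_p^m$ and $a,b\in\F_p^m$, let
\[
d_C(a,b)=\min_{c\in C}\wt(a-b+c).
\]
This is a translation-invariant pseudometric.
\end{defi}

\begin{defi}[Width]
A linear equation \emph{crosses the cut} $i\in[m-1]$ if it involves both a coordinate $\le i$ and a coordinate $>i$. A code has \emph{width at most $k$} if it is the solution set of a system of homogeneous linear equations, called \emph{checks}, of which at most $k$ cross any one cut.
\end{defi}

We informally call a code narrow if its width is small. If we form a direct sum of codes by listing their coordinates one code after another, then the coset metrics add and any common bound on the widths is preserved.

For an interval $I\subseteq[m]$, let $C_I$ be the space of codewords supported in $I$, viewed as a subspace of $\F_p^I$. We use width only through the following lemma.

\begin{lemma}\label{lem:generators}
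Let $C$ have width at most $k$, and let the interval $I$ be cut into a left part $I'$ and a right part $I''$. Then $C_{I'}\oplus C_{I''}$ has codimension at most $k$ in $C_I$.
\end{lemma}
\begin{proof}
For $c\in C_I$, let $c'\in\F_p^m$ agree with $c$ on $I'$ and vanish elsewhere. Consider the cut between $I'$ and $I''$. A check that lies entirely to its left has the same value on $c'$ as on $c$, namely zero. A check that lies entirely to its right also vanishes on $c'$. Evaluating the at most $k$ crossing checks on $c'$ defines a linear map from $C_I$ to $\F_p^k$. If $c$ is in its kernel, then $c'\in C$, and so $c=c'+(c-c')\in C_{I'}\oplus C_{I''}$.
\end{proof}

\section{Embeddings via Narrow Codes}\label{sec:strings}

In this section we realize the coset metric of a narrow code by binary strings, up to a small additive error.

\begin{theorem}\label{thm:codes}
Let $C\subseteq\F_p^m$ have width at most $k$, where $k\ge1$. Let $W=w([m])$ and $\theta\in(0,1]$. There are a map $\psi:\F_p^m\to\{0,1\}^L$ with $L\le(pkW/\theta)^{O(k\log 2m)}$ and an integer $\lambda\in[1,L]$ such that, for all $a,b\in\F_p^m$,
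\[
\lambda\cdot d_C(a,b)\ \le\ \ed(\psi(a),\psi(b))\ \le\ \lambda\cdot\bigl(d_C(a,b)+\theta\bigr).
\]
Given the checks, $\psi(a)$ can be computed in time polynomial in $L$ and the size of the input.
\end{theorem}

\subsection{Two Lossless Steps}

The first lemma sharpens the marked payload lemma of~\cite{Ope26}, which gives the bound $RDS/(D+S)$. The gain comes from charging the rows of both strings.

\begin{lemma}\label{lem:rows}
Let $u_1,\dots,u_R,v_1,\dots,v_R$ be strings of the same length that do not contain the symbol $\#$. Suppose that $\df(u_i,v_j)\ge D$ for all $i,j$, and let $S\ge D$ be an integer. Then the strings $U=\prod_i(u_i\#^S)$ and $V=\prod_j(v_j\#^S)$ satisfy $\df(U,V)\ge RD$.
\end{lemma}
\begin{proof}
Fix a longest common subsequence of $U$ and $V$, viewed as a matching of positions. It leaves $2\,\df(U,V)$ positions unmatched in the two strings together. Call the $u_i$ and $v_j$ \emph{rows}. A row is \emph{split} if its symbols are matched into at least two rows of the other string.

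Suppose that $u_i$ is not split. All its matches go to a single row $v_j$, so at least $\df(u_i,v_j)\ge D$ of its symbols are unmatched. Charge these symbols to $u_i$.

Suppose that $u_i$ is split. Then some run $\#^S$ of $V$ lies between two positions matched into $u_i$. A match of a symbol of this run would also have to go into $u_i$, which contains no $\#$. Hence the whole run is unmatched, and we charge it to $u_i$. Different rows are charged different runs, because for $i<i'$ all partners of $u_i$ precede all partners of $u_{i'}$.

Charge the rows of $V$ in the same way. The rows of $U$ are charged only row symbols of $U$ and copies of $\#$ in $V$. The rows of $V$ are charged only row symbols of $V$ and copies of $\#$ in $U$. So no position is charged twice, and $2\,\df(U,V)\ge2RD$.
\end{proof}

We first work over a large alphabet. A \emph{letter} is a pair $(\tau,\beta)$, where $\tau\in\{0,1\}^r$ is a \emph{tag} and $\beta$ is a bit. We encode letters with the delimiter code of~\cite{Ope26},
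\[
\chi(\tau,\beta)=110\ \tau_10\ \tau_20\ \cdots\ \tau_r0\ \beta0,
\]
and extend $\chi$ to strings by concatenation. Each letter becomes $\kappa=2r+5$ bits. Changing $\beta$ changes exactly one of them.

\begin{lemma}\label{lem:binary}
If $U$ and $V$ are strings of letters with $|U|=|V|$, then $\ed(\chi(U),\chi(V))\ge\df(U,V)$.
\end{lemma}
\begin{proof}
By (E3), cut $\chi(V)$ into pieces $P_1,\dots,P_{|U|}$ with $\ed(\chi(U),\chi(V))=\sum_i\ed(\chi(U[i]),P_i)$. In $\chi(V)$, the pattern $11$ occurs only where the encoding of a letter begins. So if $P_i=\chi(U[i])$, then $P_i$ is the encoding of one letter of $V$, and that letter equals $U[i]$. The indices $i$ with this property therefore give a common subsequence of $U$ and $V$. The other indices, of which there are at least $\df(U,V)$, each contribute at least $1$ to the sum.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:codes}}

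We may assume that $m$ is a power of two. Otherwise, append fewer than $m$ coordinates of weight one, require codewords to vanish on them, and extend all vectors by zeros. This preserves the width and the distances, and it at most doubles $m$ and $W$.

\paragraph{A Chain of Codes.}
Let $I$ be a dyadic interval of $[m]$. If $|I|=1$, put $C_{I,0}=\{0\}$. Otherwise, let $I'$ and $I''$ be the two halves of $I$ and put $C_{I,0}=C_{I'}\oplus C_{I''}$. In both cases $C_{I,0}$ has codimension at most $k$ in $C_I$, by $k\ge1$ or by Lemma~\ref{lem:generators}. So we can choose vectors $g_{I,1},\dots,g_{I,k}\in C_I$, possibly zero, such that the codes
\[
C_{I,j}=C_{I,0}+\operatorname{span}(g_{I,1},\dots,g_{I,j})
\]
end with $C_{I,k}=C_I$. Let $d_{I,j}$ be the coset metric of $C_{I,j}$ on $\F_p^I$. Then
\begin{align}
d_{I,0}(a,b)&=d_{I',k}(a_{|I'},b_{|I'})+d_{I'',k}(a_{|I''},b_{|I''})&&\text{if }|I|>1,\label{eq:sum}\\
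d_{I,j}(a,b)&=\min_{0\le\sigma<p}d_{I,j-1}(a+\sigma g_{I,j},b)&&\text{if }j\ge1.\label{eq:quot}
\end{align}

\paragraph{Parameters.}
We use one tag for each pair $(e,z)\in[m]\times\F_p$ and one tag for each pair $(I,j)$ with $j\in[k]$. Tags of length $r=\lceil\log(mp+2mk)\rceil$ suffice. Let $\#_{I,j}$ be the letter with tag $(I,j)$ and bit $0$. Put
\[
T=k\log 2m,\qquad R=\left\lceil\frac{2p\kappa(p+T)TW}{\theta}\right\rceil,\qquad \mu=\frac{2p\kappa(p+T)}{R},
\]
so that $R\ge p$ and $T\mu W\le\theta$. Finally, put
\[
t_{I,j}=k\log|I|+j\le T,\qquad \lambda_{I,j}=2R^{\,t_{I,j}}.
\]
Note that $t_{I,0}=t_{I',k}=t_{I'',k}$ when $|I|>1$.

\paragraph{The Strings.}
For $a\in\F_p^I$, define $U_{I,j}(a)$ by three rules.
\begin{align*}
&\text{Single coordinate:}&U_{\{e\},0}(a)&=\prod_{z=0}^{p-1}\bigl((e,z),[a_e=z]\bigr)^{w_e}.\\
&\text{Sum:}&U_{I,0}(a)&=U_{I',k}(a_{|I'})\ U_{I'',k}(a_{|I''}).\\
&\text{Quotient:}&U_{I,j}(a)&=\prod_{i=0}^{R-1}\Bigl(U_{I,j-1}(a+ig_{I,j})\ (\#_{I,j})^{\lambda_{I,j-1}w(I)}\Bigr).
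\end{align*}

\begin{claim}\label{claim:invariant}
For every dyadic interval $I$, every $0\le j\le k$ and all $a,b\in\F_p^I$:
\begin{enumerate}
\item $|U_{I,j}(a)|=\lambda_{I,j}\,(p/2+t_{I,j})\,w(I)$;
\item $\df(U_{I,j}(a),U_{I,j}(b))\ge\lambda_{I,j}\,d_{I,j}(a,b)$;
\item $\ed\bigl(\chi(U_{I,j}(a)),\chi(U_{I,j}(b))\bigr)\le\lambda_{I,j}\bigl(d_{I,j}(a,b)+t_{I,j}\,\mu\,w(I)\bigr)$.
\end{enumerate}
\end{claim}
\begin{proof}
\renewcommand\qedsymbol{$\lrcorner$}
We use induction along the three rules.

\emph{Single coordinate.} Here $t_{I,0}=0$, $\lambda_{I,0}=2$ and the length is $pw_e$. If $a_e=b_e$ the strings are equal. If $a_e\ne b_e$, then $d_{I,0}(a,b)=w_e$. The first string has $2w_e$ positions whose letters do not occur in the second, and the binary encodings differ in exactly $2w_e$ bits. All three statements follow.

\emph{Sum.} The two halves have the same values of $t$ and $\lambda$ as $(I,0)$, and $w(I)=w(I')+w(I'')$. This gives the first statement. The halves use disjoint sets of tags, so their deficits add, and~\eqref{eq:sum} gives the second. The third follows from (E1) and~\eqref{eq:sum}.

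\emph{Quotient.} Drop the subscript $I$ and write $g=g_{I,j}$. Since $\lambda_j=R\lambda_{j-1}$ and $t_j=t_{j-1}+1$, the length is
\[
R\lambda_{j-1}\bigl((p/2+t_{j-1})\,w(I)+w(I)\bigr)=\lambda_j\,(p/2+t_j)\,w(I).
\]

For the second statement, take any two row indices $i,i'$. By induction, translation invariance and~\eqref{eq:quot},
\[
\df\bigl(U_{j-1}(a+ig),U_{j-1}(b+i'g)\bigr)\ \ge\ \lambda_{j-1}\,d_{j-1}(a+(i-i')g,\,b)\ \ge\ \lambda_{j-1}\,d_j(a,b).
\]
The last quantity is at most $\lambda_{j-1}w(I)$, the length of a run of $\#_{I,j}$, and this letter does not occur in the rows. Lemma~\ref{lem:rows} gives the statement.

For the third statement, let $\sigma$ attain the minimum in~\eqref{eq:quot}. We obtain $U_j(a+\sigma g)$ from $U_j(a)$ by deleting the first $\sigma$ rows and appending $\sigma$ new rows, each with its run of markers. Hence, by the first statement,
\[
\ed\bigl(\chi(U_j(a)),\chi(U_j(a+\sigma g))\bigr)\ \le\ 2p\kappa\cdot\frac{|U_j(a)|}{R}\ \le\ \lambda_j\,\mu\,w(I).
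\]
Comparing the strings for $a+\sigma g$ and $b$ row by row, using (E1), induction and translation invariance, we get
\[
\ed\bigl(\chi(U_j(a+\sigma g)),\chi(U_j(b))\bigr)\ \le\ R\lambda_{j-1}\bigl(d_{j-1}(a+\sigma g,b)+t_{j-1}\,\mu\,w(I)\bigr).
\]
The sum of the two bounds is $\lambda_j(d_j(a,b)+t_j\,\mu\,w(I))$.
\end{proof}

Set $\psi(a)=\chi(U_{[m],k}(a))$ and $\lambda=\lambda_{[m],k}=2R^T$, and note that $d_{[m],k}=d_C$. The lower bound on $\ed(\psi(a),\psi(b))$ follows from the second statement of Claim~\ref{claim:invariant} and Lemma~\ref{lem:binary}. The upper bound follows from the third statement and $T\mu W\le\theta$. The length is $L=\kappa\lambda(p/2+T)W$. Since $m\le W$, the numbers $\kappa$, $T$ and $R$ are all at most $(pkW/\theta)^{O(1)}$, so $L\le(pkW/\theta)^{O(T)}$. The vectors $g_{I,j}$ are found by Gaussian elimination, and the string is then written out by following the rules. \qed

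\section{From Metric Spaces to Narrow Codes}\label{sec:flows}

We now show that a metric that roughly respects a hierarchy sits exactly inside the coset metric of a narrow code.

\begin{theorem}\label{thm:flows}
Let $(X,d)$ be an $N$-point metric space with integer distances. Suppose that a hierarchy of depth $H$ and a positive integer $s$ satisfy
\begin{equation}\label{eq:respect}
\diam Q(x,y)\le s\cdot d(x,y)\qquad\text{for all }x\ne y.
\end{equation}
Let $p\ge N^2$ be a prime and let $m=N(N-1)$. Then there are weights in $[\diam X]$, a code $C\subseteq\F_p^m$ of width at most $2sH+1$, and vectors $a_x\in\F_p^m$ such that
\[
d_C(a_x,a_y)=2\,d(x,y)\qquad\text{for all }x,y\in X.
\]
\end{theorem}

\begin{proof}
The coordinates are the ordered pairs $(u,v)$ of distinct points, and $(u,v)$ has weight $d(u,v)$. List the points so that every cluster is contiguous, and sort the coordinates by their first entry. For a vector $f$, define the \emph{outflow} at a point and the \emph{error} on an unordered pair by
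\[
\operatorname{out}_f(u)=\sum_{v\ne u}f(u,v),\qquad \operatorname{err}_f\{u,v\}=f(u,v)+f(v,u).
\]
For a cluster $Q$, let $E_Q$ be the set of unordered pairs $\{u,v\}$ with $Q(u,v)=Q$. These sets partition the pairs. Assign distinct nonzero elements $\alpha_{uv}\in\F_p$ to the unordered pairs. The code $C$ is defined by two kinds of checks:
\begin{align}
\operatorname{out}_f(u)&=0&&\text{for every point }u,\label{eq:vertex}\\
\sum_{\{u,v\}\in E_Q}\alpha_{uv}^{\,i}\,\operatorname{err}_f\{u,v\}&=0&&\text{for every cluster }Q\text{ and }0\le i<2s.\label{eq:cluster}
\end{align}

\paragraph{Width.}
The check~\eqref{eq:vertex} is supported in the interval of coordinates whose first entry is $u$. The checks~\eqref{eq:cluster} are supported in the interval of coordinates whose first entry lies in $Q$. A coordinate lies in one interval of the first kind and in at most $H$ of the second. So at most $2sH+1$ checks cross any cut.

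\paragraph{The Vectors.}
For $x\ne y$, let $f_{xy}$ be $1$ at $(x,y)$, $-1$ at $(y,x)$ and $0$ elsewhere, and let $f_{xx}=0$. All errors of $f_{xy}$ vanish, and its outflow at $u$ is $[u=x]-[u=y]$. Fix a point $o$ and set $a_x=f_{xo}$. The coset $a_x-a_y+C$ is then the set of vectors $f$ that satisfy~\eqref{eq:cluster} and
\begin{equation}\label{eq:demand}
\operatorname{out}_f(u)=[u=x]-[u=y]\qquad\text{for all }u.
\end{equation}
It contains $f_{xy}$, so $d_C(a_x,a_y)\le2d(x,y)$.

\paragraph{Lower Bound.}
Let $x\ne y$ and let $f$ be any vector in this coset. We must show that $\wt(f)\ge2d(x,y)$. Call a cluster $Q$ \emph{corrupt} if $\operatorname{err}_f$ is nonzero on some pair of $E_Q$, and \emph{clean} otherwise.

\begin{claim}\label{claim:corrupt}
If $Q$ is corrupt, then the coordinates belonging to pairs of $E_Q$ contribute at least $2\diam Q$ to $\wt(f)$.
\end{claim}
\begin{proof}
\renewcommand\qedsymbol{$\lrcorner$}
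The equations~\eqref{eq:cluster} for $Q$ form a Vandermonde system, in which any $2s$ or fewer columns are linearly independent. So more than $2s$ pairs of $E_Q$ have nonzero error. Each of them has a nonzero coordinate, whose weight is at least $\diam Q/s$ by~\eqref{eq:respect}.
\end{proof}

Define a graph $G$ on $X$ with two kinds of edges. A pair $\{u,v\}$ is a \emph{flow edge} if $Q(u,v)$ is clean and $f(u,v)\ne0$. In that case $f(v,u)=-f(u,v)$ is also nonzero, so the pair contributes $2d(u,v)$ to $\wt(f)$. In addition, we join every two points that lie in a common corrupt cluster.

\begin{claim}\label{claim:connected}
The points $x$ and $y$ are connected in $G$.
\end{claim}
\begin{proof}
\renewcommand\qedsymbol{$\lrcorner$}
Let $Z$ be the component of $x$, and suppose that $y\notin Z$. Summing~\eqref{eq:demand} over $u\in Z$ gives
\[
1=\sum_{u\in Z,\ v\notin Z}f(u,v)+\sum_{\{u,v\}\subseteq Z}\operatorname{err}_f\{u,v\}.
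\]
A pair in the first sum is not an edge of $G$. So its cluster $Q(u,v)$ is clean and $f(u,v)=0$. In the second sum, only pairs from sets $E_Q$ with $Q$ corrupt can contribute. Such a cluster is a clique of $G$, so it is either disjoint from $Z$ or contained in $Z$. In the latter case the pairs of $E_Q$ contribute zero in total, by~\eqref{eq:cluster} with $i=0$. Hence $1=0$ in $\F_p$, a contradiction.
\end{proof}

Take a path from $x$ to $y$ in $G$ with the fewest edges. Assign each edge of the path that is not a flow edge to a corrupt cluster containing both of its endpoints. No cluster is used twice. Otherwise it would contain two nonconsecutive vertices of the path, and the path could be shortened. By the triangle inequality,
\[
2d(x,y)\ \le\sum_{\text{flow edges }\{u,v\}}2d(u,v)\ +\sum_{Q\text{ corrupt}}2\diam Q.
\]
By Claim~\ref{claim:corrupt}, and since the sets $E_Q$ are disjoint, the terms on the right are bounded by the contributions of disjoint sets of coordinates to $\wt(f)$. Thus $2d(x,y)\le\wt(f)$.
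\end{proof}

\section{Adding Distances by Concatenation}\label{sec:concat}

Plain concatenation can decrease the sum of edit distances. Here we show that suitable fixed separators prevent this, at a constant rate. We need a binary string whose long substrings match themselves poorly. Such strings are a weak form of synchronization strings~\cite{HS21,CHL19}, and we include the standard proof of their existence.

\begin{lemma}\label{lem:sync}
There is an integer $\ell_0$ such that, for every $n$, some $Z\in\{0,1\}^n$ satisfies $\slcs(Y,Y)<0.95\,|Y|$ for all substrings $Y$ of length at least $\ell_0$. Such a string can be found in expected polynomial time.
\end{lemma}
\begin{proof}
Choose $Z$ uniformly at random. For an interval $I$ of length $\ell\ge\ell_0$, let $A_I$ be the event that its substring violates the bound. Put $h=\lceil0.95\ell\rceil$. There are at most $\binom{\ell}{h}^2\le2^{0.58\ell}$ alignments of $I$ with itself that have $h$ pairs. An alignment with no vertical pair is an increasing partial map with no fixed point. Its orbits are strictly monotone, so its pairs form disjoint paths on $I$. All $h$ pairs therefore join equal bits with probability $2^{-h}$. Hence $\Pr[A_I]\le2^{-\ell/3}$.

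Put $z_I=2^{-|I|/6}$, and choose $\ell_0\ge6$ so that $\sum_{t\ge\ell_0}t\,2^{-t/6}\le1/12$. At most $\ell+t\le\ell t$ intervals of length $t$ meet $I$, and $1-z\ge4^{-z}$ for $0\le z\le1/2$. So the product of $1-z_J$ over the intervals $J$ of length at least $\ell_0$ that meet $I$ is at least $4^{-\ell/12}=2^{-\ell/6}$. The local lemma applies. Each event can be tested by dynamic programming, so resampling takes expected polynomial time.
\end{proof}

\begin{lemma}\label{lem:concat}
There is a constant $c_1$ with the following property. For all $n,\ell\ge1$ there are binary strings $S_1,\dots,S_{n-1}$ of length $c_1\ell$ such that, for all binary strings $u_i,v_i$ with $|u_i|=|v_i|\le\ell$,
\[
\ed\bigl(u_1S_1u_2\cdots S_{n-1}u_n,\ v_1S_1v_2\cdots S_{n-1}v_n\bigr)=\sum_{i=1}^n\ed(u_i,v_i).
\]
\end{lemma}

The case $\ell=1$ is the constant rate embedding of the Hamming cube from~\cite{BDG26}, with a worse constant.

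\begin{proof}
Let $c_1=\max\{80,\ell_0\}$, and cut a string $Z$ from Lemma~\ref{lem:sync} into the separators $S_1,\dots,S_{n-1}$. Call the two concatenations $U$ and $V$, and call the $u_i$ and $v_i$ blocks. The upper bound follows from (E1).

For the lower bound, fix an alignment of $U$ and $V$. The separators occupy the same positions in both strings. A position $t$ in a separator is an \emph{anchor} if $(t,t)$ belongs to the alignment. Treat positions $0$ and $|U|+1$ as the anchors of two imaginary separators $S_0$ and $S_n$.

Let $S_i$ and $S_{i+h}$ be consecutive among the separators that contain an anchor. Consider the segment strictly between the last anchor of $S_i$ and the first anchor of $S_{i+h}$. No aligned pair crosses an anchor, so the alignment restricts to this segment. The segments are disjoint and together contain all blocks. It therefore suffices to show that this segment costs at least $\sum_{j=i+1}^{i+h}\ed(u_j,v_j)$.

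If $h=1$, this follows from (E2). Suppose that $h\ge2$. The separator symbols in the segment form a substring $Y$ of $Z$ with $|Y|\ge(h-1)c_1\ell$. The segment contains no anchor. So, by Lemma~\ref{lem:sync}, fewer than $0.95|Y|$ of these symbols in $U$ are aligned with equal separator symbols in $V$. At most $h\ell$ of them are aligned with symbols of blocks. All the others are deleted or substituted, so the segment costs at least
\[
\frac{|Y|}{20}-h\ell\ \ge\ 4(h-1)\ell-h\ell\ \ge\ h\ell\ \ge\ \sum_{j=i+1}^{i+h}\ed(u_j,v_j).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first obtain a length that is quasi-polynomial in both $N$ and $\Phi$. We then make the dependence on $\Phi$ linear.

\begin{lemma}\label{lem:quasi}
Let $\eps\in(0,\frac12]$, and let $(X,d)$ be an $N$-point metric space whose nonzero distances lie in $[1,\Phi]$. It has an embedding with distortion $1+\eps$, length $L\le2^{O(\eps^{-1}\log N\cdot\log^3(N\Phi/\eps))}$ and scale $\lambda\in[1,L]$.
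\end{lemma}
\begin{proof}
Sample $J=\lceil\Phi^2\log N\rceil$ independent hierarchies from Theorem~\ref{thm:frt}. For the $j$th one, put $\rho_j(x,y)=\diam Q_j(x,y)$ for $x\ne y$, with diameters measured in $d$, and put $\rho_j(x,x)=0$. Two clusters that share a point are nested, so $\rho_j$ is a metric.

For $x\neq y$, the ratio $\rho_j(x,y)/d(x,y)$ lies in $[0,\Phi]$ and has mean at most $c_0\log N$. By Hoeffding's inequality, its average over $j$ exceeds $K=c_0\log N+1$ with probability at most $e^{-2J/\Phi^2}\le N^{-2}$. So, with probability at least $1/2$,
\begin{equation}\label{eq:average}
\frac1J\sum_{j=1}^J\rho_j(x,y)\le K\,d(x,y)\qquad\text{for all }x,y.
\end{equation}
We sample again until this holds.

Let $s_0=\lceil(K+2)/\eps\rceil$, and define
\[
d_j(x,y)=\bigl\lceil s_0\,d(x,y)+\rho_j(x,y)\bigr\rceil.
\]
Rounding up preserves the triangle inequality, so $d_j$ is a metric with integer distances. If $u,v\in Q_j(x,y)$, then both $d(u,v)$ and $\rho_j(u,v)$ are at most $\rho_j(x,y)$. Hence
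\[
d_j(u,v)\ \le\ (s_0+1)\lceil\rho_j(x,y)\rceil\ \le\ (s_0+1)\,d_j(x,y).
\]
Thus $d_j$ and the $j$th hierarchy satisfy~\eqref{eq:respect} with $s=s_0+1$.

Fix a prime $p\in[N^2,2N^2]$, and apply Theorem~\ref{thm:flows} to each $d_j$. Let $C$ be the direct sum of the $J$ codes, and let $a_x$ be the concatenation of the $J$ vectors for $x$. Then $d_C(a_x,a_y)=2\sum_jd_j(x,y)$. For $x\ne y$, using~\eqref{eq:average} and $d(x,y)\ge1$, we get
\[
2Js_0\,d(x,y)\ \le\ d_C(a_x,a_y)\ \le\ d_C(a_x,a_y)+1\ \le\ 2J(s_0+K+2)\,d(x,y).
\]
Apply Theorem~\ref{thm:codes} to $C$ with $\theta=1$. The map $x\mapsto\psi(a_x)$ has distortion at most $1+(K+2)/s_0\le1+\eps$. Its scale is a positive integer, and it is at most $L$ because edit distances are at most $L$.

The width of $C$ is at most $k=O(\eps^{-1}\log N\log2\Phi)$. The numbers $p$, $k$, $m$ and $W$ are all at most $(N\Phi/\eps)^{O(1)}$. So $\log L=O(k\log^2(N\Phi/\eps))$, as claimed.
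\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to obtain distortion $1+O(\eps)$. Rescale so that the nonzero distances lie in $[1,\Phi]$. We write $d$ as an approximate sum of pseudometrics, each of which sees only a window of scales. Let $q=\lceil1/\eps\rceil$ and $B=\lceil N/\eps\rceil$. The index $j$ ranges over the integers with $j\ge-q$ and $B^j<\Phi$.

Give the pair $\{u,v\}$ length $0$ if $d(u,v)\le B^j$, and length $d(u,v)$ otherwise. Let $d^{(j)}$ be the resulting shortest-path pseudometric, and put $d_j=\min\{d^{(j)},B^{j+q}\}$. A shortest path has fewer than $N$ edges, so $d-NB^j\le d^{(j)}\le d$. The nonzero values of the pseudometric $d_j/B^j$ lie in $[1,B^q]$.

\begin{claim}\label{claim:scales}
For all $x,y$, we have $(q-1)(1-\eps)\,d(x,y)\le\sum_jd_j(x,y)\le(q+2)\,d(x,y)$.
\end{claim}
\begin{proof}
\renewcommand\qedsymbol{$\lrcorner$}
Let $x\ne y$ and $D=d(x,y)$, and choose $i\ge-1$ with $B^i<D\le B^{i+1}$. The terms with $j>i$ vanish. The $q$ terms with $i-q<j\le i$ are each at most $D$. The terms with $j\le i-q$ sum to at most $\sum_{j\le i-q}B^{j+q}\le2D$. This proves the upper bound. Each of the $q-1$ indices with $i-q<j<i$ is in the allowed range and satisfies
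\[
d_j(x,y)\ \ge\ \min\{D-NB^{i-1},\,B^{i+1}\}\ \ge\ (1-\eps)D.\qedhere
\]
\end{proof}

Discard the indices for which $d_j$ is identically zero. For each remaining $j$, identify points at $d_j$-distance zero and apply Lemma~\ref{lem:quasi} to $d_j/B^j$. This gives a map $\varphi_j$ on $X$ with distortion $1+\eps$ for $d_j/B^j$, scale $\lambda_j\in[1,L_0]$ and length at most
\[
L_0=2^{O(\eps^{-1}\log N\cdot(q\log B)^3)}=2^{O(\eps^{-4}\log^4(N/\eps))}.
\]
Put $\Lambda=L_0B^q/\eps$ and $n_j=\lceil\Lambda B^j/\lambda_j\rceil$. Since $\Lambda B^j/\lambda_j\ge1/\eps$, we have $\Lambda\le n_j\lambda_j/B^j\le(1+\eps)\Lambda$.

Form $\varphi(x)$ by taking $n_j$ copies of $\varphi_j(x)$ for each $j$ and joining all these blocks by Lemma~\ref{lem:concat}. Then
\[
\Lambda\sum_jd_j(x,y)\ \le\ \ed(\varphi(x),\varphi(y))\ \le\ (1+\eps)^2\Lambda\sum_jd_j(x,y).
\]
By Claim~\ref{claim:scales}, the distortion is $1+O(\eps)$. There are at most $\sum_j2\Lambda B^j\le4\Lambda\Phi$ blocks, so the length is $O(\Lambda\Phi L_0)=\Phi\cdot2^{O(\eps^{-4}\log^4(N/\eps))}$. Randomness is used only for~\eqref{eq:average} and Lemma~\ref{lem:sync}, and both conditions can be verified. Every step takes expected time polynomial in the length bound and the size of the input.
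\end{proof}

\section{Exact and Constant Rate Embeddings}\label{sec:exact}

For a strict metric, we can set aside a small equilateral part and use it to cancel the error in Theorem~\ref{thm:codes}.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Put $d'(x,y)=2d(x,y)-1$ for $x\ne y$. Since $d$ is strict and integral, $d'$ is a metric. It satisfies~\eqref{eq:respect} for the hierarchy $\{X\}$ with $s=2\Phi$. Apply Theorem~\ref{thm:flows} with a prime $p\in[N^2,2N^2]$, and then Theorem~\ref{thm:codes} with $\theta=1/N$. We obtain a map $\psi$ on $X$ of length $L\le(N\Phi)^{O(\Phi\log N)}$ and an integer $\lambda\le L$ such that, for $x\ne y$,
\[
\ed(\psi(x),\psi(y))=4\lambda\,d(x,y)-2\lambda+t_{xy},
\]
where each $t_{xy}$ is an integer in $[0,\lambda/N]$.

Define binary vectors $b(x)$ as follows. For each unordered pair $\{x,y\}$, take $t_{xy}$ coordinates that are $1$ exactly in $b(x)$ and $b(y)$. For each $x$, take $2\lambda-\sum_{y\ne x}t_{xy}\ge0$ coordinates that are $1$ only in $b(x)$. Every vector has $2\lambda$ ones, so there are at most $2\lambda N$ coordinates, and $\ham(b(x),b(y))=4\lambda-2t_{xy}$ for $x\ne y$.

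Use Lemma~\ref{lem:concat} to join two copies of $\psi(x)$ and the bits of $b(x)$, treating each bit as its own block. The resulting strings have length $O(NL^2)$, and for $x\ne y$ their edit distance is
\[
2\bigl(4\lambda\,d(x,y)-2\lambda+t_{xy}\bigr)+\bigl(4\lambda-2t_{xy}\bigr)=8\lambda\,d(x,y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Embed $M$ into $\{0,1\}^\ell$ by Theorem~\ref{thm:main}, or, in the strict rational case, by Theorem~\ref{thm:exact} after clearing denominators. The length $\ell$ does not depend on $n$. Given $x\in M^n$, join the images of $x_1,\dots,x_n$ by Lemma~\ref{lem:concat}. The distortion does not increase, and the length is at most $(1+c_1)\ell n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graphs}]
Assume $\eps\le1/2$. Write $d=\min\{d_G,r\}$, and let $b=1+\delta+\dots+\delta^r$ bound the size of a ball of radius $r$ in $G$. By the Gilbert--Varshamov bound, there are a constant $q$, a length $n=O(\log N)$ and words $\gamma(x)\in[q]^n$, one for each vertex, any two of which agree in at most $\eps n/b$ positions.

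Let $M=\{0,\dots,r\}^q$ with the $\ell_\infty$ metric. For $i\in[n]$, define $F_i(x)\in M$ as follows. Its coordinate $a\in[q]$ is the $d$-distance from $x$ to the set $\{z:\gamma(z)_i=a\}$, or $r$ if that set is empty. Each $F_i$ is $1$-Lipschitz for $d$.

Fix $x\ne y$. For at least $(1-\eps)n$ indices $i$, no vertex $z\ne x$ with $d_G(y,z)\le r$ has $\gamma(z)_i=\gamma(x)_i$. For such an index, coordinate $\gamma(x)_i$ equals $0$ in $F_i(x)$ and $d(x,y)$ in $F_i(y)$. So $(F_1,\dots,F_n)$ embeds $d$ into $M^n$ with distortion $1/(1-\eps)$. Apply Theorem~\ref{thm:rate} and rescale $\eps$.
\end{proof}

\section{Lower Bounds on the Length}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The images of a closest pair are distinct, so their edit distance is at least $1$. The images of a farthest pair are then at distance at least $\Phi/D$, and this is at most the length.

For the second statement, take any bipartite graph with $N/2$ labeled vertices on each side. Put adjacent vertices at distance $1$, vertices on the same side at distance $2$, and all other pairs at distance $3$. This is a metric. Given an embedding with distortion less than $3$ and length at most $L$, the edges are exactly the pairs from opposite sides whose edit distance is at most some threshold in $\{0,\dots,L\}$. So the strings and the threshold determine the graph. If all these metrics have such embeddings, then
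\[
2^{N^2/4}\ \le\ (L+1)\,2^{(L+1)N}\ \le\ 2^{(L+1)(N+1)},
\]
and hence $L\ge(N-5)/4$.
\end{proof}

Two questions remain. The first is to close the gap between Theorems~\ref{thm:main} and~\ref{thm:lower}.

\begin{ques}
For fixed $\eps>0$, does every $N$-point metric space with aspect ratio $\Phi$ embed into the edit metric with distortion $1+\eps$ and length $\mathrm{poly}(N,\Phi)$?
\end{ques}

The second concerns tight triangle inequalities. In our construction, the rows discarded by a shift no longer pay for any other difference between the strings. The resulting error is tiny, but we can cancel it only when the triangle inequalities have slack.

\begin{ques}
Does every finite metric space with rational distances have a $1$-embedding into the edit metric?
\end{ques}

\begin{thebibliography}{BDGK24}

\bibitem[ADG$^+$03]{ADG03}
A.~Andoni, M.~Deza, A.~Gupta, P.~Indyk, and S.~Raskhodnikova.
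Lower bounds for embedding edit distance into normed spaces.
In \emph{SODA}, 2003.

\bibitem[AKO10]{AKO10}
A.~Andoni, R.~Krauthgamer, and K.~Onak.
Polylogarithmic approximation for edit distance and the asymmetric query complexity.
In \emph{FOCS}, 2010.

\bibitem[Bar96]{Bar96}
Y.~Bartal.
Probabilistic approximation of metric spaces and its algorithmic applications.
In \emph{FOCS}, 1996.

\bibitem[BDG$^+$26]{BDG26}
S.~Bhattacharya, S.~Dey, E.~Goldenberg, M.~Habib, B.~Haeupler, Karthik C.~S., and M.~Kouck\'y.
Constant rate isometric embeddings of Hamming metric into edit metric.
In \emph{ICALP}, 2026. arXiv:2504.03605.

\bibitem[BDGK24]{BDGK24}
S.~Bhattacharya, S.~Dey, E.~Goldenberg, and M.~Kouck\'y.
Many flavors of edit distance.
In \emph{FSTTCS}, 2024.

\bibitem[BL08]{BL08}
F.~Baudier and G.~Lancien.
Embeddings of locally finite metric spaces into Banach spaces.
\emph{Proceedings of the AMS}, 136, 2008.

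\bibitem[Bou85]{Bou85}
J.~Bourgain.
On Lipschitz embedding of finite metric spaces in Hilbert space.
\emph{Israel Journal of Mathematics}, 52, 1985.

\bibitem[CHL$^+$19]{CHL19}
K.~Cheng, B.~Haeupler, X.~Li, A.~Shahrasbi, and K.~Wu.
Synchronization strings: Highly efficient deterministic constructions over small alphabets.
In \emph{SODA}, 2019.

\bibitem[FRT04]{FRT04}
J.~Fakcharoenphol, S.~Rao, and K.~Talwar.
A tight bound on approximating arbitrary metrics by tree metrics.
\emph{Journal of Computer and System Sciences}, 69, 2004.

\bibitem[HS21]{HS21}
B.~Haeupler and A.~Shahrasbi.
Synchronization strings: Codes for insertions and deletions approaching the Singleton bound.
\emph{Journal of the ACM}, 68, 2021.

\bibitem[KN06]{KN06}
S.~Khot and A.~Naor.
Nonembeddability theorems via Fourier analysis.
\emph{Mathematische Annalen}, 334, 2006.

\bibitem[KR09]{KR09}
R.~Krauthgamer and Y.~Rabani.
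Improved lower bounds for embeddings into $L_1$.
\emph{SIAM Journal on Computing}, 38, 2009.

\bibitem[LLR95]{LLR95}
N.~Linial, E.~London, and Y.~Rabinovich.
The geometry of graphs and some of its algorithmic applications.
\emph{Combinatorica}, 15, 1995.

\bibitem[MN08]{MN08}
M.~Mendel and A.~Naor.
Metric cotype.
\emph{Annals of Mathematics}, 168, 2008.

\bibitem[MT10]{MT10}
R.~Moser and G.~Tardos.
A constructive proof of the general Lov\'asz local lemma.
\emph{Journal of the ACM}, 57, 2010.

\bibitem[Ope26]{Ope26}
OpenAI.
Edit distance in $\ell_1$: Matching bounds up to constants in the exponent.
Preprint, September 2026. \texttt{github.com/openai/math}.

\bibitem[OR07]{OR07}
R.~Ostrovsky and Y.~Rabani.
Low distortion embeddings for edit distance.
\emph{Journal of the ACM}, 54, 2007.

\bibitem[Var98]{Var98}
A.~Vardy.
Trellis structure of codes.
In \emph{Handbook of Coding Theory}. Elsevier, 1998.

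\end{thebibliography}

\end{document}
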